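\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\RR}{\mathcal R}
\renewcommand{\SS}{\mathcal S}
\newcommand{\KK}{\mathcal K}
\newcommand{\UU}{\mathcal U}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cors}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{nb}{Remark}[section]

\title{\bf Isolatedness of characteristic points and regularity of the blow-up curve for 1-d wave equations with nonlinearities of arbitrarily fast growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider blow-up solutions of
$$\partial_t^2u-\partial_x^2u=f(u),$$
with no restriction on the sign or the size of the data. The nonlinearity is odd at infinity, grows at least like $u^p$ for some $p>1$, and belongs to a Hardy field. Examples are $|u|^{p-1}u\ln^a(2+u^2)$ for any real $a$, $\sinh u$ and $ue^{u^2}$. We prove that the set of characteristic points is locally finite. Outside this set, the blow-up curve is spacelike and $C^1$, and the solution is asymptotic to a Lorentz transform of the ODE solution. We also find the blow-up rate at every point. For sign-changing solutions, the geometric results were known for pure powers and their lower order perturbations. The proof uses neither a decomposition into solitons nor a Liouville theorem. Its main step shows that the solution cannot oscillate along a light ray ending on the blow-up curve.
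\end{abstract}

\section{Introduction}

We study the singularities of solutions to
\begin{equation}\label{gen}
\partial_t^2u=\partial_x^2u+f(u),\qquad (u,\partial_tu)|_{t=0}=(u_0,u_1)\in H^1_{loc}(\R)\times L^2_{loc}(\R),
\end{equation}
where $f:\R\to\R$ is locally Lipschitz and satisfies:
\begin{itemize}
\item[(H1)] for some $p>1$, $f(u)\ge u^p$ for large $u$;
\item[(H2)] the germ of $f$ at $+\infty$ belongs to a Hardy field;
\item[(H3)] $f(-u)=-f(u)$ for large $u$.
\end{itemize}
A Hardy field is a field of germs at $+\infty$ of real functions which is closed under differentiation. Its elements are eventually monotone and of constant sign. Every Hardy field is contained in one which contains $\R$ and is closed under taking primitives, exponentials, and logarithms of positive germs (see \cite{Ro,AD}). In particular, (H2) holds for every function built from $u$ and constants by algebraic operations, $\exp$ and $\ln$. There is no upper bound on the growth of $f$. Thus we may take
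$$|u|^{p-1}u\ln^a(2+u^2),\qquad |u|^{p-1}u\ln^a\ln(10+u^2)\qquad(a\in\R),$$
as well as $\sinh u$, $ue^{u^2}$ or $\sinh(\sinh u)$.

For large $u$, set
\begin{equation}\label{deftau}
F(u)=\int_0^uf,\qquad \tau(u)=\int_u^\infty\frac{dv}{\sqrt{2F(v)}},\qquad U=\tau^{-1},\qquad q_\infty=\lim_{u\to\infty}\frac{uf(u)}{F(u)}\in(2,\infty].
\end{equation}
Then $U(T-t)$ solves $u''=f(u)$ near $T$ and blows up at time $T$. If $f/F\to\infty$, that is, if $f$ grows faster than every exponential $e^{Cu}$, \emph{we assume in addition that} $(u_0,u_1)\in C^1(\R)\times C^0(\R)$.

\medskip

By a solution in the backward cone $\KK_{x_0,T_0}=\{0\le t<T_0-|x-x_0|\}$ we mean a continuous function satisfying d'Alembert's integral equation. It is unique, and it exists for small $T_0$. Let $T(x_0)$ be the supremum of the admissible $T_0$. Either $T\equiv\infty$, or $T$ is a positive $1$-Lipschitz function. In the second case $u$ is called a blow-up solution. It is defined in $D=\{0\le t<T(x)\}$, and $\Gamma=\{(x,T(x))\}$ is its blow-up curve (see \cite{Al}). For every $x_0$,
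\begin{equation}\label{unb}
u\text{ is unbounded in }\KK_{x_0,T(x_0)}.
\end{equation}
Indeed, otherwise a contraction argument would extend $u$ to a slightly larger cone, since the added region has small area.

A point $x_0$ is \emph{non-characteristic} if, for some $\delta_0<1$,
\begin{equation}\label{nonchar}
T(x)\ge T(x_0)-\delta_0|x-x_0|\quad\text{for $x$ near }x_0.
\end{equation}
The set of these points is $\RR$, and $\SS=\R\setminus\RR$ is the set of \emph{characteristic} points.

\medskip

Caffarelli and Friedman \cite{CF} proved that $\Gamma$ is $C^1$ and spacelike for nonlinearities of power type, under positivity assumptions. For $f(u)=|u|^{p-1}u$ and arbitrary data, the theory is due to Merle and Zaag. Starting from the Lyapunov functional of Antonini and Merle \cite{AM}, they obtained the blow-up rate and the profile \cite{MZ03,MZ07}. They then proved that $\RR$ is open and $T\in C^1(\RR)$ \cite{MZ08} (Nouaili \cite{No} obtained $C^{1,\alpha}$), that characteristic points exist and carry several solitons \cite{MZ12a}, and that they are isolated \cite{MZ12b}. See also \cite{CZ} and the survey \cite{Za}. Hamza and Zaag \cite{HZ13} extended this description to lower order perturbations of the power. These proofs rest on the explicit self-similar solutions and on the spectral analysis of the equation near them.

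Much less is known when the leading term of $f$ is not a power. For $|u|^{p-1}u\ln^a(2+u^2)$, Hamza and Zaag found the blow-up rate at non-characteristic points \cite{HZ20}; Roy and Zaag \cite{RZ} treated the double logarithm. Recently, Hamza and Zaag \cite{HZ26} reached characteristic points when $a<0$, and left the case $a>0$ open. For $f(u)=e^u$, Godin \cite{Go} obtained a $C^1$ spacelike curve for smooth data, and Azaiez, Masmoudi and Zaag \cite{AMZ} estimated the rate for rougher data. Solutions of that equation are locally bounded below, which excludes blow-up with both signs. Explicit singular solitons of the integrable sinh-Gordon equation were studied in \cite{Po}.

\medskip

We show that neither scaling invariance nor polynomial growth is needed for the regularity of $\Gamma$ and the isolatedness of characteristic points.

\begin{thm}[Geometry of the blow-up curve and blow-up profile]\label{t1}
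Assume {\rm(H1)--(H3)} and let $u$ be a blow-up solution of \eqref{gen}.
\begin{itemize}
\item[(i)] The set $\SS$ is locally finite.
\item[(ii)] Let $x_0\in\RR$. There are $\alpha>0$, $\theta\in\{-1,1\}$ and a neighborhood of $x_0$ on which $T$ is $C^{1,\alpha}$, $|T'|<1$, and, uniformly as $T(x)-t\to0$,
\begin{equation}\label{profile}
u(x,t)=\theta\,U\left(\frac{T(x)-t}{\sqrt{1-T'(x)^2}}\Big(1+O\big((T(x)-t)^\alpha\big)\Big)\right).
\end{equation}
\item[(iii)] A point $x_0$ belongs to $\SS$ if and only if $u$ is unbounded both from above and from below in every neighborhood of $(x_0,T(x_0))$ in $D$.
\end{itemize}
\end{thm}

To state the rate, we use the null coordinates $\xi=\frac{t+x}2$ and $\eta=\frac{t-x}2$, in which the equation reads $u_{\xi\eta}=f(u)$. Given a vertex $(x_0,T_0)$ with null coordinates $(\xi_0,\eta_0)$, let
\begin{equation}\label{defXY}
X=\xi_0-\xi,\qquad Y=\eta_0-\eta,\qquad
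\UU(X,Y)=\begin{cases}U(\sqrt{XY})&\text{if }q_\infty<\infty,\\ \sqrt{U(X)U(Y)}&\text{if }q_\infty=\infty.\end{cases}
\end{equation}
The cone is $\{X>0,\ Y>0,\ X+Y\le T_0\}$. For a pure power the two formulas for $\UU$ coincide.

\begin{thm}[Blow-up rate at every point]\label{t2}
Under the same assumptions, let $x_0\in\R$ and $T_0=T(x_0)$. There are $\rho_0,c,C>0$ such that $|u|\le C\,\UU(X,Y)$ for $0<X,Y\le\rho_0$, and
$$\sup_{0<X\le\rho_0}\frac{|u|}{\UU(X,Y)}\ge c\qquad\text{for all small }Y>0.$$
\end{thm}

\begin{cor}\label{c3}
Assume {\rm(H1)} and {\rm(H2)}, and let $u$ be a blow-up solution.
\begin{itemize}
\item[(i)] If $f$ is bounded below on $\R$, then $\SS=\emptyset$ and Theorem \ref{t1}(ii) holds at every point, with $\theta=1$.
\item[(ii)] If $f$, $u_0$ and $u_1$ are odd, then $0\in\SS$.
\end{itemize}
\end{cor}

\begin{nb}
For $f(u)=|u|^{p-1}u\ln^a(2+u^2)$, the function $U(\rho)$ is comparable to $\rho^{-\frac2{p-1}}|\ln\rho|^{-\frac a{p-1}}$. Theorem \ref{t2} thus gives the rate at characteristic points for all real $a$, in pointwise form; the estimate of \cite{HZ26} is stated in a weighted energy norm. For $f(u)=\sinh u$, \eqref{profile} becomes
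$$|u(x,t)|=\ln\frac{4(1-T'(x)^2)}{(T(x)-t)^2}+O\big((T(x)-t)^\alpha\big).$$
For $f(u)=e^u$, Corollary \ref{c3} gives $e^u\sim2(1-T'(x)^2)(T(x)-t)^{-2}$ for all data in $H^1_{loc}\times L^2_{loc}$. This is the ODE behavior expected in \cite{AMZ} at that regularity.
\end{nb}

\begin{nb}
We do not obtain the multi-soliton expansion or the corner shape of $\Gamma$ at characteristic points, which are known for the pure power \cite{MZ12a,MZ12b,CZ}. Nonlinearities such as $u\ln^a(2+u^2)$, which violate (H1), are not covered.
\end{nb}

The proof has three ingredients.

The first is a choice of similarity variables. We reparametrize each null coordinate separately, by means of $U$ when $q_\infty=\infty$. For every $f$, this gives a damped Klein--Gordon equation whose potential is monotone in time up to integrable errors. Hence the total dissipation is finite. The virial correction of the energy that we use comes from \cite{HZ12,HZ20,HZ26}, and the approximation of a cone by smaller ones comes from \cite{MZ07}.

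The second is the main new point. We combine the dissipation with the conservation of the null energy flux to show that $u$ tends to $+\infty$ or to $-\infty$ along each side of any backward cone with vertex on $\Gamma$. This sign then propagates outside the cone. The argument replaces the modulation analysis of \cite{MZ12b}, also for the pure power.

The third concerns points near which $u$ has one sign. That positivity excludes characteristic points goes back to \cite{CF} and \cite{MZ12a}. We use a maximum principle and an oscillation estimate for a first order system of relaxation type.

\medskip

The letters $c,C$ denote positive constants which may depend on $f$ and $u$, and $a\asymp b$ means $cb\le a\le Cb$. Sections \ref{sec2}, \ref{sec3} and \ref{sec4} treat the three ingredients in turn. The theorems are proved in Section \ref{sec5}. Hypothesis (H2) serves to obtain elementary properties of $f$, which are collected in the appendix.

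\section{A Lyapunov functional in adapted similarity variables}\label{sec2}

The goal of this section is Proposition \ref{lyap}. We first define the variables, then derive an energy inequality, and finally integrate it.

\subsection{The similarity variables}

It is convenient to modify $F$ near the origin. Fix a large $r_0\ge1$ and let $R_0=e^{r_0}$. We keep $F$ on $[R_0,\infty)$ and extend it to an even $C^1$ function which is a multiple of a power of $|u|$ on $[-R_0,R_0]$. Set
$$W=\sqrt{2F},\qquad \Theta(r)=\ln F(e^r),\qquad q(r)=\Theta'(r).$$
For $r_0$ large, $q$ is monotone on $\R$, $q\ge q_0$ for some $q_0>2$, $f=F'$ outside $[-R_0,R_0]$, and $\tau$ is a decreasing bijection of $(0,\infty)$.

We consider vertices $(x_0,T_0)$ with $0<T_0\le T(x_0)$, in a fixed bounded set, and define
\begin{equation}\label{scaling}
X=\ell(y),\quad Y=\ell(z),\quad s=\frac{y+z}2,\quad\zeta=\frac{y-z}2,\qquad u=A(s)\,w(y,z),
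\end{equation}
with the following functions $\ell$ and $A$.
\begin{itemize}
\item \emph{Case I: $q_\infty<\infty$.} Let $\gamma=\frac{q_\infty}2-1$ and $\ell(y)=Ke^{-\gamma y}$, and define $A(s)>0$ by $F(A)/A^2=e^{2\gamma s}$.
\item \emph{Case II: $q_\infty=\infty$.} Let $\ell(y)=K\tau(e^y)$ and $A(s)=e^s$.
\end{itemize}
The constant $K\ge1$ is chosen so that $\ell(r_0)\ge T_0$ for all our vertices. The cone becomes
$$\Omega=\{\ell(y)+\ell(z)\le T_0\}\subset[r_0,\infty)^2,$$
and $\partial\Omega$ corresponds to $t=0$. Let $J=-\ell'$ and $\beta=A'/A$. By Lemma \ref{lemA},
\begin{equation}\label{facts}
0.9\le\beta\le1.1,\quad \beta(s)\to1,\quad J\text{ is decreasing},\quad \ell\le CJ,\quad A\asymp\UU(X,Y).
\end{equation}
Since $u_{ss}-u_{\zeta\zeta}=4u_{yz}=4J(y)J(z)f(u)$, we get
\begin{equation}\label{A}
w_{ss}-w_{\zeta\zeta}+2\beta w_s+(\beta^2+\beta')w=V_w(y,z,w)+g,
\end{equation}
where
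\begin{equation}\label{defV}
V(y,z,w)=\frac{4J(y)J(z)}{A^2}F(Aw),\qquad g=\frac{4J(y)J(z)}A(f-F')(u).
\end{equation}
Note that $|g|\le C/A$, so that $\iint_\Omega g^2\le C$. We write $V_y$, $V_z$ and $V_s=V_y+V_z$ for the derivatives at fixed $w$, and we set
$$N=w^2+wV_w.$$
The following lemma is proved in the appendix.

\begin{lem}\label{lemV}
There are a nonincreasing integrable function $\epsilon(s)$ and a function $\epsilon_0(s)$ tending to $0$ such that $|\beta'|\le\min(\epsilon,\epsilon_0)$ and, for $y,z\ge r_0$,
\begin{gather}
0\le q_0V\le wV_w,\qquad V\le C|w|^{q_0}\ \text{ if }|w|\le1,\label{V1}\\
|V_y|+|V_z|\le CN,\label{V2}\\
-V_s\le\min\{\epsilon(s)\ln(e+|w|),\,\epsilon_0(s)\}\,N.\label{V3}
\end{gather}
\end{lem}

\begin{prop}[Finite dissipation and uniform bounds]\label{lyap}
There is a constant $C$, independent of the vertex, such that
\begin{equation}\label{diss}
\iint_\Omega w_s^2+\sup_{s_*}\iint_{\Omega\cap\{|s-s_*|\le2\}}\big(|\nabla w|^2+N\big)\le C.
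\end{equation}
Moreover $|w|\le C$, and $w$ is $\frac12$-H\"older continuous on $\Omega$ with constant $C$.
\end{prop}

\subsection{Energy estimates}

By d'Alembert's formula, $u$ is the sum of an $H^1_{loc}$ function of $\xi$, an $H^1_{loc}$ function of $\eta$, and a $C^1$ function with continuous mixed derivative. The integrations by parts in this paper are justified by smoothing these three terms.

Fix $q_1\in(2,q_0)$ and let $E=\frac12(w_s^2+w_\zeta^2+\beta^2w^2)-V$.

\begin{lem}\label{lemE}
There is $\mu_0\in(0,1)$ with the following property. Let $\mu(s)$ be Lipschitz, with $0<\mu\le2\mu_0$ and $|\mu'|\le\mu_0\mu$, and let $\chi(s)=\exp(-q_1\int_{r_0}^s\mu)$. Then
\begin{equation}\label{ident}
\partial_s\Big\{\chi\big[E-\mu(ww_s+\beta w^2)\big]\Big\}-\partial_\zeta\Big\{\chi(w_s-\mu w)w_\zeta\Big\}=-\chi B,
\end{equation}
where $|B|\le C(|\nabla w|^2+N+g^2)$. At every point where $|\beta'|\le\mu_0\mu$ and $-V_s\le\mu_0\mu N$, we have
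\begin{equation}\label{coer}
B\ge w_s^2+c\mu\,(w_\zeta^2+N)-Cg^2.
\end{equation}
\end{lem}

\begin{proof}
Multiplying \eqref{A} by $w_s$ and by $w$, we obtain
\begin{align*}
\partial_sE-\partial_\zeta(w_sw_\zeta)&=-2\beta w_s^2-V_s-\beta'(ww_s-\beta w^2)+gw_s,\\
\partial_s(ww_s+\beta w^2)-\partial_\zeta(ww_\zeta)&=w_s^2-w_\zeta^2-\beta^2w^2+wV_w+gw.
\end{align*}
Hence \eqref{ident} holds with
\begin{align*}
B={}&2\beta w_s^2+\mu\Big[\tfrac{q_1+2}2w_s^2+\tfrac{q_1-2}2(w_\zeta^2+\beta^2w^2)+wV_w-q_1V\Big]\\
&+V_s+(\mu'-q_1\mu^2)(ww_s+\beta w^2)+\beta'(ww_s-\beta w^2)-g(w_s-\mu w).
\end{align*}
The bound on $|B|$ follows from Lemma \ref{lemV}. By \eqref{V1}, the bracket is at least $c_0(w_s^2+w_\zeta^2+N)$, where $c_0>0$ depends only on $q_0$ and $q_1$. Under the two pointwise conditions, the second line is at least $-C\mu_0\mu(w_s^2+N)-\frac12w_s^2-Cg^2$, with $C$ depending only on $q_1$. It remains to take $\mu_0$ small.
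\end{proof}

\subsection{Proof of Proposition \ref{lyap}}

We may assume $T_0<T(x_0)$. Indeed, the bounds are uniform, and $w$ converges locally uniformly and in $H^1_{loc}$ as $T_0\uparrow T(x_0)$. Then $u$ is bounded in the cone, and $\Lambda=e+\sup_\Omega|w|$ is finite. Unless otherwise stated, constants do not depend on $\Lambda$ or on the vertex.

\medskip\noindent\textbf{Step 1: Choice of $\mu$.}
Fix $s_1\ge r_0$ such that $\epsilon_0\le\mu_0^2$ on $[s_1,\infty)$ and $q_1\int_{s_1}^\infty\epsilon\le\mu_0$. Given $s_*$, let
$$\nu(s)=\min\Big\{\mu_0,\ \frac{\ln\Lambda}{\mu_0}\,\epsilon(\max(s,s_1))\Big\},\qquad
\mu(s)=\mu_0e^{-\mu_0|s-s_*|}+\mu_0\int_{-\infty}^se^{-\mu_0(s-s')}\nu(s')\,ds'.$$
Since $\nu$ is nonincreasing, we have $\nu\le\mu\le2\mu_0$ and $|\mu'|\le\mu_0\mu$. By Lemma \ref{lemV}, inequality \eqref{coer} holds for $s\ge s_1$. Moreover $q_1\int_{r_0}^\infty\mu\le C+\ln\Lambda$, so that $c/\Lambda\le\chi\le1$.

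\medskip\noindent\textbf{Step 2: Integration of \eqref{ident}.}
We integrate over $\Omega\cap\{s\le S\}$. We have
$$\tfrac12(w_s^2+w_\zeta^2)\,d\zeta+w_sw_\zeta\,ds=w_y^2\,dy-w_z^2\,dz,\qquad w_s\,d\zeta+w_\zeta\,ds=w_y\,dy-w_z\,dz.$$
Thus the flux through a part of the boundary is at most a constant times
\begin{equation}\label{flux}
\int w_y^2|dy|+w_z^2|dz|+(w^2+V)(|dy|+|dz|).
\end{equation}
Now $u_y^2\,dy=J(y)u_\xi^2\,d\xi$ and $u_z^2\,dz=J(z)u_\eta^2\,d\eta$, while $J$ is bounded and $A$ grows exponentially. On $\partial\Omega$, \eqref{flux} is therefore bounded in terms of the initial data. On $\{s=S\}$, it is $O(SA(S)^{-2})$ with a constant depending on the vertex, so it tends to $0$ as $S\to\infty$.

On $\Omega\cap\{s\le s_1\}$ we have $X,Y\ge c$, hence $t\le T(x)-2c$. This region lies in a fixed compact subset of $D$, and the integral of $|B|$ over it is at most $C$. Since $\mu\ge c$ for $|s-s_*|\le2$, we conclude that
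\begin{equation}\label{dissL}
\iint_\Omega w_s^2+\iint_{\Omega\cap\{|s-s_*|\le2\}}\big(|\nabla w|^2+N\big)\le C\Lambda.
\end{equation}

\medskip\noindent\textbf{Step 3: Bounds on null segments.}
Multiply \eqref{A} by $w_y$. Using \eqref{V2}, we find
$$\big|\partial_z(2w_y^2+w^2)-\partial_y[V(y,z,w)]\big|\le C\big(|\nabla w|^2+N+g^2\big).$$
Let $(y_*,z_*)\in\Omega$. Take a cutoff function equal to $1$ on $[y_*,y_*+1]\times\{z_*\}$ and supported in $[y_*-1,y_*+2]\times[z_*-1,z_*+1]$, and integrate against it over $\Omega\cap\{z\le z_*\}$. The terms on $\partial\Omega$ are controlled by \eqref{flux}. Thus \eqref{dissL} gives
\begin{equation}\label{null}
\int_{y_*}^{y_*+1}(w_y^2+w^2)(y,z_*)\,dy\le C\Lambda.
\end{equation}
By the Sobolev inequality on an interval, $\Lambda^2\le C\Lambda$, that is, $\Lambda\le C$. Now \eqref{dissL} gives \eqref{diss}. The H\"older bound follows from \eqref{null} and the same estimate with $y$ and $z$ exchanged. \qed

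\section{Behavior on the boundary of the light cone}\label{sec3}

In this section the vertex $P_0=(x_0,T(x_0))$ lies on $\Gamma$. We call $\{\xi=\xi_0,\ \eta<\eta_0,\ t\ge0\}$ the \emph{right edge} of its cone. It corresponds to $y=+\infty$. All statements have analogues for the left edge, by the reflection $x\mapsto-x$. We write $A(y,z)$ for $A(\frac{y+z}2)$.

\begin{prop}[No oscillation along the edges]\label{edge}
Assume that the right edge is contained in $D$, and let $\phi(z)$ be the value of $u$ at $X=0$, $Y=\ell(z)$. There are $\theta\in\{-1,1\}$, $c>0$ and a function $\bar y(z)\to\infty$ such that, for all large $z$,
\begin{gather}
\theta\phi(z)\ge c\,e^{0.9z},\label{e1}\\
\theta w(\bar y(z),z)\ge c,\qquad\text{and}\qquad \theta w(y,z)>0\ \text{ for all }y\ge\bar y(z).\label{e2}
\end{gather}
\end{prop}

\subsection{The null energy flux}

Let $z_0$ be given by $\ell(z_0)=T(x_0)$, and set
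$$M(z)=1+\int_{z_0}^zF(\phi(z'))J(z')\,dz'.$$

\begin{lem}\label{lemM}
The function $M$ is unbounded, and for $(y,z)\in\Omega$,
\begin{gather}
|u(y,z)-\phi(z)|^2\le CJ(y)M(z),\qquad u(y,z)^2+\phi(z)^2\le CM(z),\label{M1}\\
J(y)M'(z)\le C\Big|\frac{\phi(z)}{A(y,z)}\Big|^{q_0-2}\phi(z)^2\qquad\text{if }|\phi(z)|\le A(y,z).\label{M2}
\end{gather}
\end{lem}

\begin{proof}
We have $\partial_\eta(\frac12u_\xi^2)=\partial_\xi\int_0^uf$, and $\int_0^uf=F(u)+O(1)$. Integrate this identity over the triangle $\{X\ge0,\ Y\ge\ell(z),\ t\ge0\}$. The terms on $t=0$ are bounded by the data, and $d\eta=J(z)\,dz$ on the edge. Hence
$$\int_{\{Y=\ell(z),\ X\ge0,\ t\ge0\}}u_\xi^2\,d\xi\le CM(z).$$
The Cauchy--Schwarz inequality, applied from either end of this segment, gives \eqref{M1}, since $\ell\le CJ$. By \eqref{unb}, $M$ is unbounded. Finally, $J(y)M'(z)=\frac14A^2V(y,z,\phi/A)$, so \eqref{M2} follows from \eqref{V1}.
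\end{proof}

\subsection{Proof of Proposition \ref{edge}}

The idea is to find a region, at finite $y$, where $u$ is close to $\phi$ and $w$ is not too small. There the dissipation forces $\phi$ to grow like $e^z$.

Fix $y_0$ with $\ell(y_0)=T(x_0)/2$, so that $(y,z)\in\Omega$ for $y,z\ge y_0$. We will choose $\kappa>0$ small, and then $\delta>0$ small in terms of $\kappa$. In both steps below, the constants in the estimates involving $\kappa$ or $\delta$ do not depend on these parameters. We say that $z\ge y_0$ is \emph{good} if there is $y\ge y_0$ such that
\begin{equation}\label{good}
|\phi(z)|=\delta A(y,z)\qquad\text{and}\qquad J(y)M(z)\le\kappa^2\phi(z)^2.
\end{equation}

\medskip\noindent\textbf{Step 1: There are arbitrarily large good values of $z$.}
Suppose not, and let $z$ be large. If $|\phi(z)|\ge\delta A(y_0,z)$, pick $y\ge y_0$ with $|\phi(z)|=\delta A(y,z)$. Then $\phi(z)^2<\kappa^{-2}J(y)M(z)$, and \eqref{M2} gives $M'\le C\kappa^{-2}\delta^{q_0-2}M$. If $|\phi(z)|<\delta A(y_0,z)$, then \eqref{M2} at $y_0$ and \eqref{M1} give $M'\le C\delta^{q_0-2}M$.

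In both cases $M'\le\lambda M$, where $\lambda=C\kappa^{-2}\delta^{q_0-2}$ is as small as we wish. Hence $\phi^2=O(M)=O(e^{\lambda z})$. Since $A(y_0,z)\ge ce^{0.45z}$, a second use of \eqref{M2} at $y_0$ gives
$$M'(z)=O\Big(\exp\big(\tfrac12q_0\lambda z-0.45(q_0-2)z\big)\Big).$$
For small $\lambda$ this is integrable. Then $M$ is bounded, which contradicts Lemma \ref{lemM}.

\medskip\noindent\textbf{Step 2: If $z$ is good and large, then $z+1$ is good.}
Let $y$ be as in \eqref{good}. We may assume $\phi(z)>0$. Let $\sigma_*$ be the largest number in $[0,1]$ such that $|\phi(z+\sigma)|\le3\phi(z)$ for $0\le\sigma\le\sigma_*$. For such $\sigma$, \eqref{M2} and \eqref{good} give
\begin{equation}\label{s21}
J(y)M(z+\sigma)\le(\kappa^2+C\delta^{q_0-2})\phi(z)^2\le2\kappa^2\phi(z)^2.
\end{equation}
Since $J$ is decreasing, \eqref{M1} yields
\begin{equation}\label{s22}
|u(y',z+\sigma)-\phi(z+\sigma)|\le C\kappa\,\phi(z)\qquad\text{for all }y'\ge y.
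\end{equation}
On the other hand, $w_s=w_y+w_z$, so that
$$\int_y^{y+1}|w(y'+\sigma,z+\sigma)-w(y',z)|\,dy'\le\Big(\iint_{\Omega\cap\{z\le z'\le z+1\}}w_s^2\,dy'dz'\Big)^{1/2}.$$
By \eqref{diss}, the right-hand side is at most $\kappa\delta$ if $z$ is large, whatever the value of $y$. Thus the integrand is at most $\kappa\delta$ at some $y'\in[y,y+1]$.

Multiply this inequality by $A(y'+\sigma,z+\sigma)$. This factor equals $(1+o(1))e^\sigma A(y',z)$ as $z\to\infty$, and it is at most $C\phi(z)/\delta$. We get
$$|u(y'+\sigma,z+\sigma)-(1+o(1))e^\sigma u(y',z)|\le C\kappa\,\phi(z).$$
Together with \eqref{s22}, this gives, for large $z$,
\begin{equation}\label{s23}
|\phi(z+\sigma)-e^\sigma\phi(z)|\le C\kappa\,\phi(z),\qquad0\le\sigma\le\sigma_*.
\end{equation}
We fix $\kappa$ so that $C\kappa\le\frac1{10}$ in \eqref{s22} and \eqref{s23}. Since $e+\frac1{10}<3$, we have $\sigma_*=1$, and $\phi(z+1)\ge2.6\,\phi(z)$. As $A(y,z+1)\le e^{0.55}A(y,z)$, there is $y_1\ge y$ with $\phi(z+1)=\delta A(y_1,z+1)$. By \eqref{s21},
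$$J(y_1)M(z+1)\le2\kappa^2\phi(z)^2\le\kappa^2\phi(z+1)^2.$$
Hence $z+1$ is good.

\medskip\noindent\textbf{Conclusion.}
We start from a large good value and iterate Step 2. Since $2.6>e^{0.9}$, \eqref{s23} gives \eqref{e1}. At each iteration, set $\bar y(z+\sigma)=y$ for $0\le\sigma<1$. By \eqref{s22} and \eqref{s23}, we have $\theta u(y',z+\sigma)\ge0.8\,\delta A(y,z)$ for $y'\ge y$, which is \eqref{e2}. Finally $\bar y\to\infty$, by \eqref{good}, \eqref{e1} and the bound $A(y,z)\le Ce^{0.55(y+z)}$. \qed

\subsection{Two geometric consequences}

\begin{cors}\label{strict}
We have $|T(x)-T(x')|<|x-x'|$ for $x\ne x'$. In particular, both edges of every cone with vertex on $\Gamma$ lie in $D$.
\end{cors}

\begin{proof}
Otherwise $\Gamma$ contains a null segment. After a reflection, it lies on a line $\eta=\eta_0$. Let $P_0$ be its upper endpoint and $P_1$ another of its points. The right edge of $P_1$ lies in the open cone of $P_0$, hence in $D$. By \eqref{e1} at $P_1$, we have $|u|\ge ce^{0.9z}$ along it. In the variables of $P_0$, this edge is a line $y=y_1$, with the same $z$. Proposition \ref{lyap} at $P_0$ gives $|u|\le CA(y_1,z)\le Ce^{0.55z}$, a contradiction.
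\end{proof}

Next we use the identity
\begin{equation}\label{goursat}
u(\xi,\eta)=u(\xi_1,\eta)+u(\xi,\eta_1)-u(\xi_1,\eta_1)+\int_{\xi_1}^\xi\int_{\eta_1}^\eta f(u),
\end{equation}
valid for every rectangle contained in $D$.

\begin{cors}\label{strip}
Let $P_0\in\Gamma$ and let $\theta$ be given by Proposition \ref{edge}. There are $\xi_2>\xi_0$ and $\eta_1<\eta_0$ such that $\theta u>R_0$ in $D\cap\big([\xi_0,\xi_2]\times[\eta_1,\eta_0)\big)$.
\end{cors}

\begin{proof}
Assume $\theta=1$. Choose $\eta_1$ such that $u(\xi_0,\eta)\ge R_0+2$ for $\eta_1\le\eta<\eta_0$. Then choose $\xi_2$ such that $[\xi_0,\xi_2]\times\{\eta_1\}\subset D$ and $|u(\xi,\eta_1)-u(\xi_0,\eta_1)|\le1$ on this segment. If $u\ge R_0$ on a rectangle $[\xi_0,\xi]\times[\eta_1,\eta]$ of our region, then $f(u)\ge0$ there, and \eqref{goursat} gives $u\ge R_0+1$ on it. The claim follows by continuity.
\end{proof}

\section{Regularity near points where the solution keeps a sign}\label{sec4}

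\begin{prop}\label{pos}
Let $P_0=(x_0,T(x_0))$. If $u$ is bounded below in a neighborhood of $P_0$ in $D$, then the conclusion of Theorem \ref{t1}(ii) holds near $x_0$, with $\theta=1$. In particular $x_0\in\RR$. If $u$ is bounded above, the same holds with $\theta=-1$.
\end{prop}

\begin{proof}
The two cases are symmetric, and we treat the first. By Corollary \ref{strict}, there are arbitrarily small rectangles $Q=[\xi_1,\xi_2]\times[\eta_1,\eta_2]$ which contain $P_0$ in their interior and whose past sides $\{\xi=\xi_1\}$ and $\{\eta=\eta_1\}$ lie in $D$.

\medskip\noindent\textbf{Step 1: The solution tends to $+\infty$.}
For small $Q$ we have $f(u)\ge-C$ in $Q\cap D$. By \eqref{goursat}, $u$ is there the sum of a bounded function and a function nondecreasing in $\xi$ and in $\eta$. By \eqref{unb} and Corollary \ref{strict}, $u$ takes arbitrarily large values in $Q\cap\KK_{x_0,T(x_0)}$. The future of any point of this set is a neighborhood of $P_0$. Hence $u\to+\infty$ at $P_0$. The same holds at nearby points of $\Gamma$. We shrink $Q$ so that $u\ge R_0+1$ in $Q\cap D$.

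\medskip\noindent\textbf{Step 2: A maximum principle.}
We choose $m_1(\xi)$ and $m_2(\eta)$ in $L^2$ such that $u_\xi-m_1$ and $u_\eta-m_2$ are continuous and positive in $Q\cap D$. By (H2), there are two possibilities.
\begin{itemize}
\item If $f/F$ is bounded at infinity, take $m_1=u_\xi(\cdot,\eta_1)-1$ and $m_2=u_\eta(\xi_1,\cdot)-1$. Then $u_\xi-m_1=1+\int_{\eta_1}^\eta f(u)$, and similarly for $u_\eta-m_2$.
\item If $f/F\to\infty$, then $u\in C^1(D)$, and we take $m_1=m_2=0$. Indeed, $M$ is unbounded, so $\int f(u)\,d\eta=+\infty$ along the right edge. Thus $u_\xi>0$ at some point of this edge in $Q$. By continuity and $u_{\xi\eta}>0$, we get $u_\xi>0$ near $P_0$ in $D$. The same holds for $u_\eta$, and we shrink $Q$ again.
\end{itemize}
Define
$$\pi_1=\ln\frac{u_\xi-m_1}{W(u)},\qquad\pi_2=-\ln\frac{u_\eta-m_2}{W(u)},\qquad h=\frac{f(u)}{W(u)}.$$
Since $u_{\xi\eta}=f(u)$ and $W'=f/W$, we have
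$$\partial_\eta\pi_1=h(e^{-\pi_1}-e^{-\pi_2})-\frac f{2F}m_2,\qquad\partial_\xi\pi_2=h(e^{\pi_1}-e^{\pi_2})+\frac f{2F}m_1.$$
In both cases above, this system takes the form
\begin{equation}\label{relax}
\partial_\eta\pi_1=h_1(\pi_2-\pi_1)+O(|m_2|),\qquad\partial_\xi\pi_2=h_2(\pi_1-\pi_2)+O(|m_1|).
\end{equation}
Here $h_1$ and $h_2$ are continuous and positive, and they are comparable to $h$ wherever $\pi_1$ and $\pi_2$ are bounded.

On a subrectangle of $Q$ with past corner $(\xi',\eta')$, let $I=C\int_{\xi'}^\xi|m_1|+C\int_{\eta'}^\eta|m_2|$. For any constant $k$ and either sign, the functions $\psi_i=\pm(\pi_i-k)+I$ satisfy
\begin{equation}\label{super}
\partial_\eta\psi_1+h_1\psi_1\ge h_1\psi_2,\qquad\partial_\xi\psi_2+h_2\psi_2\ge h_2\psi_1.
\end{equation}
If a solution of \eqref{super} is nonnegative on the past sides of a rectangle, it is nonnegative in the part of the rectangle lying in $D$. Indeed, on compact subrectangles the negative parts satisfy $\psi_1^-\le C\int\psi_2^-d\eta$ and $\psi_2^-\le C\int\psi_1^-d\xi$, so they vanish by iteration. Applying this principle in $Q$, we see that $\pi_1$ and $\pi_2$ are bounded in $Q\cap D$.

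Let $P'=(\xi',\eta')\in\Gamma$ be close to $P_0$. For small $\rho$, put
$$B_\rho=D\cap\{|\xi-\xi'|\le\rho,\ |\eta-\eta'|\le\rho\},\qquad v=u-\int_{\xi'}^\xi m_1-\int_{\eta'}^\eta m_2.$$
Then $|u-v|\le C\rho^{1/2}$ in $B_\rho$. By Lemma \ref{lemA}(ii), the logarithmic derivatives of $W$ and $\tau$ are $O(f/F)$. Since either $f/F$ is bounded or $v=u$, we have in $B_\rho$
\begin{equation}\label{tauv}
\begin{gathered}
\tau(u)=\tau(v)\big(1+O(\rho^{1/2})\big),\\
-\partial_\xi[\tau(v)]=e^{\pi_1}\big(1+O(\rho^{1/2})\big),\qquad-\partial_\eta[\tau(v)]=e^{-\pi_2}\big(1+O(\rho^{1/2})\big).
\end{gathered}
\end{equation}
Take first $P'=P_0$. The function $\tau(v)$ tends to $0$ on $\Gamma$, and both its derivatives lie between $-C$ and $-c$. Integrating in $t$ and using Lemma \ref{lemA}(ii), we get near $P_0$
\begin{equation}\label{hsize}
h_1\asymp h_2\asymp\frac1{\tau(u)}\asymp\frac1{T(x)-t}.
\end{equation}
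Given two nearby points of $\Gamma$, we may also integrate along the two null segments joining them to the point $(\min\xi,\min\eta)$. This shows that $|\Delta\xi|\asymp|\Delta\eta|$ along $\Gamma$. In other words, $\Gamma$ is uniformly spacelike near $P_0$.

\medskip\noindent\textbf{Step 3: Decay of the oscillation.}
Take $P'$ as the origin of $(\xi,\eta)$, and let
$$\operatorname{osc}(\rho)=\sup_{B_\rho}\max(\pi_1,\pi_2)-\inf_{B_\rho}\min(\pi_1,\pi_2).$$
Since $\Gamma$ is uniformly spacelike, there is $l\ge1$, independent of $P'$ and $\rho$, such that $T(x)-t\asymp\rho$ on the set
$$G=\{(\xi,\eta)\in[-3l\rho,\rho]^2:\ \min(\xi,\eta)\le-l\rho\}.$$
Let $k_-$ and $k_+$ be the infimum and the supremum which define $\operatorname{osc}(3l\rho)$. Let $\psi_i=\pi_i-k_-+I\ge0$, where $I$ is based at $(-3l\rho,-3l\rho)$, so that $I\le C\rho^{1/2}$. By \eqref{super} and \eqref{hsize}, we have in $G$
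\begin{equation}\label{harn}
\psi_2(\xi,\eta)\ge\frac c\rho\int_{-3l\rho}^\xi\psi_1(\xi'',\eta)\,d\xi'',\qquad\psi_1(\xi,\eta)\ge\frac c\rho\int_{-3l\rho}^\eta\psi_2(\xi,\eta'')\,d\eta''.
\end{equation}
Let $k$ be the mean of $\pi_1$ over $[-3l\rho,-2l\rho]^2$. Inserting the first inequality into the second, we find $\psi_1\ge c(k-k_-)$ on $G\cap[-2l\rho,\rho]^2$. The first inequality then gives $\psi_2\ge c(k-k_-)$ on $G\cap[-l\rho,\rho]^2$. This last set is the union of the past sides of $[-l\rho,\rho]^2$. By the maximum principle,
$$\pi_i\ge k_-+c(k-k_-)-C\rho^{1/2}\quad\text{in }B_\rho.$$
In the same way, $\pi_i\le k_+-c(k_+-k)+C\rho^{1/2}$ in $B_\rho$. Therefore
$$\operatorname{osc}(\rho)\le(1-c)\operatorname{osc}(3l\rho)+C\rho^{1/2}.$$
By iteration, $\operatorname{osc}(\rho)\le C\rho^\alpha$ for some $\alpha\in(0,\frac12)$, uniformly for $P'$ near $P_0$. Hence $\pi_1$ and $\pi_2$ have a common limit $\vartheta(P')$ at $P'$, and $\vartheta$ is $C^\alpha$ along $\Gamma$.

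\medskip\noindent\textbf{Step 4: Conclusion.}
Write $P'=(x',T(x'))$ and $\vartheta=\vartheta(P')$. We integrate \eqref{tauv} along the segments which join the past corner of $B_\rho$ to $P'$ and to a point $(x,t)\in B_\rho$. This gives
\begin{align*}
\tau(u(x,t))&=e^\vartheta(\xi'-\xi)+e^{-\vartheta}(\eta'-\eta)+O(\rho^{1+\alpha})\\
&=(T(x')-t)\cosh\vartheta+(x'-x)\sinh\vartheta+O(\rho^{1+\alpha}).
\end{align*}
Letting $t\to T(x)$, we see that $T'(x')$ exists and equals $-\tanh\vartheta(P')$. Thus $T$ is $C^{1,\alpha}$ and $|T'|<1$. Taking $x=x'$ and $\rho=T(x')-t$, we obtain \eqref{profile}.
\end{proof}

\section{Proof of Theorems \ref{t1} and \ref{t2}}\label{sec5}

We first show that $u$ keeps a sign near every non-characteristic point. We then collect the results.

\subsection{The sign near a non-characteristic point}

\begin{prop}\label{sign}
If $x_0\in\RR$, then $u$ has a constant sign in a neighborhood of $P_0=(x_0,T(x_0))$ in $D$.
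\end{prop}

\begin{proof}
Let $w$ be associated with the vertex $P_0$.

\medskip\noindent\textbf{Step 1: Decay in $\zeta$.}
We claim that, as $\min(y,z)\to\infty$,
\begin{equation}\label{decay}
|w|\le Ce^{-0.9|\zeta|}\ \text{ in both cases},\qquad|w|\le(1+o(1))e^{-|\zeta|}\ \text{ in Case II}.
\end{equation}
Let $(x,t)$ be a point of the cone with $\rho=T(x_0)-t=X+Y$ small. By \eqref{nonchar}, $T(x)\ge t+c_1\rho$, where $c_1=1-\delta_0$. Let $\tilde w$ be associated with the vertex $(x,t+c_1\rho)$. In its variables, $(x,t)$ is the diagonal point $(\tilde s,\tilde s)$ with $\ell(\tilde s)=c_1\rho/2$. By Proposition \ref{lyap} and Lemma \ref{lemA}, $|u(x,t)|\le CU(\rho)$. Since $\rho\ge\ell(\min(y,z))$, we get $|u|\le CA(\min(y,z))$. This is the first bound, because $s-\min(y,z)=|\zeta|$.

In Case II, we show that $|\tilde w(\tilde s,\tilde s)|\le1+o(1)$. Suppose that $|\tilde w(\tilde s,\tilde s)|\ge e^{3d}$ for a fixed $d>0$. By the H\"older bound, $|\tilde w|\ge e^{2d}$ on a square $[\tilde s,\tilde s+d']^2$, where $d'\le\min(d,1)$ does not depend on $(x,t)$. On this square, by \eqref{VII},
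$$V\ge\exp\big(\Theta(\tilde s+2d)-\Theta(\tilde s+d)\big)\ge e^{dq(\tilde s)}.$$
For large $\tilde s$ this contradicts \eqref{diss}. Therefore $|u(x,t)|\le(1+o(1))U(c_1\rho/2K)$. By Lemma \ref{lemA}(ii), $U(c_1\rho/2K)\sim U(\rho)\le e^{\min(y,z)}$, and the second bound follows.

\medskip\noindent\textbf{Step 2: The limits of $w$ do not vanish.}
By \eqref{e2} and \eqref{decay}, there is $L$ such that $|\bar y(z)-z|\le2L$ for large $z$. We choose $L$ so that the same holds for the left edge.

Let $s_n\to\infty$, and regard $w$ as a function of $(s,\zeta)$. By Proposition \ref{lyap}, a subsequence of $w(s_n+s,\zeta)$ converges locally uniformly to a function $w_\infty(\zeta)$ which does not depend on $s$. It tends to $0$ at infinity by \eqref{decay}. It is not identically zero, by \eqref{e2} and the bound on $\bar y(z)-z$. We claim that $w_\infty$ has no zero.

In Case I, \eqref{VI} shows that $V_w\to b|w|^{q_\infty-2}w$ locally uniformly as $s\to\infty$, for some $b>0$. By \eqref{A}, $w_\infty''=w_\infty-b|w_\infty|^{q_\infty-2}w_\infty$. The decay gives $(w_\infty')^2=w_\infty^2-\frac{2b}{q_\infty}|w_\infty|^{q_\infty}$. A zero of $w_\infty$ would thus be double, and would force $w_\infty\equiv0$.

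In Case II, fix $\zeta_0>0$ and consider a bounded range of $\zeta$ with $|\zeta|\ge\zeta_0$. Where $w\ne0$, put $d=-\ln|w|$ and $r=s-d$. By \eqref{decay}, $d\ge\zeta_0/2$ for large $s$. By \eqref{VII} and the convexity of $\Theta$,
$$|V_w|=\frac{q(r)V}{|w|}\le Cq(r)e^{\Theta(r)-\Theta(s)+d}\le Cq(r)e^{-q(r)d/2}\le\frac C{\zeta_0}\,q(r)d\,e^{-q(r)d/2}.$$
Either $r\ge s/2$ or $d\ge s/2$, so $q(r)d\to\infty$ and $V_w\to0$ uniformly. Hence $w_\infty''=w_\infty$ for $\zeta\ne0$. Being continuous and decaying, $w_\infty$ is a nonzero multiple of $e^{-|\zeta|}$.

\medskip\noindent\textbf{Step 3: Conclusion.}
Since the sequence $s_n$ was arbitrary, $w$ does not vanish on $\{|\zeta|\le L,\ s\ge S\}$ for some $S$. Let $\theta$ be its sign on this connected set. By \eqref{e2}, $w$ has the sign of the right edge on $\{\zeta\ge L\}$ for large $z$. Likewise it has the sign of the left edge on $\{\zeta\le-L\}$ for large $y$. Both signs must equal $\theta$, so $\theta u>0$ in the cone near $P_0$. The remaining part of $D$ near $P_0$ is covered by the strip of Corollary \ref{strip} and by its analogue on the left.
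\end{proof}

\subsection{Conclusion of the proofs}

\begin{proof}[Proof of Theorem \ref{t1}]
Let $x_0\in\R$. By Corollary \ref{strict}, if $x>x_0$ is close to $x_0$, then $(x,T(x))$ satisfies $\xi_0<\xi<\xi_2$ and $\eta_1<\eta<\eta_0$, in the notation of Corollary \ref{strip}. Hence $u$ has one sign near this point, and $x\in\RR$ by Proposition \ref{pos}. The same holds for $x<x_0$. Thus $\SS$ has no accumulation point, which is (i). Propositions \ref{sign} and \ref{pos} together give (ii) and (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
By \eqref{facts}, $|u|/\UU\asymp|w|$. The upper bound is in Proposition \ref{lyap}. The lower bound follows from \eqref{e2}, which applies by Corollary \ref{strict}, and from $\bar y(z)\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c3}]
(i) Fix $x_0$ and let $\KK=\KK_{x_0,T(x_0)+1}$. By d'Alembert's formula, $u\ge-C_1$ in $\KK\cap D$. Modify $f$ on $(-\infty,-C_1)$ so that (H3) holds. By uniqueness and \eqref{unb}, neither the solution nor its domain changes inside $\KK$. Proposition \ref{pos} now applies at $x_0$.

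(ii) By uniqueness, $u(0,t)=0$ for $t<T(0)$. This is incompatible with \eqref{profile}.
\end{proof}

\appendix
\section{Elementary properties of the nonlinearity}

We enlarge the Hardy field of (H2) as explained in the introduction. For large $u$, it then contains $F$, $\Theta(\ln u)$, $q(\ln u)$, and all the expressions formed below from these functions and their derivatives. We will use repeatedly that a nonnegative, integrable and eventually monotone function is eventually nonincreasing and tends to $0$. We take $r_0$ so large that $\frac{q_\infty-2}{q-2}\in[0.9,1.1]$ in Case I, and that, in Case II, $q$ is either a convex or a concave function of $\Theta$ on $[r_0,\infty)$.

\begin{lem}\label{lemA}
\begin{itemize}
\item[(i)] We have $q_\infty>2$. The function $\omega(r)=\operatorname{ess\,sup}_{r'\ge r}|q'(r')|q(r')^{-3/2}$ is bounded on $\R$ and integrable at $+\infty$.
\item[(ii)] As $u\to\infty$, $\tau W/u\sim2/(q(\ln u)-2)$, and $f\tau/W$ has a finite positive limit. For each $c>0$ we have $U(c\rho)\asymp U(\rho)$ as $\rho\to0$. In Case II, $U(c\rho)\sim U(\rho)$.
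\item[(iii)] The properties \eqref{facts} hold.
\end{itemize}
\end{lem}

\begin{proof}
(i) By l'H\^opital's rule and (H1), $q_\infty=\lim\Theta(r)/r\ge p+1$. Since $q$ is monotone and $q\ge q_0$, the function $|q'|q^{-3/2}$ is integrable. It is therefore eventually nonincreasing.

(ii) With $u=e^r$, we have
$$\frac d{dr}\,\frac{2u}{(q-2)W}=-\frac uW\Big(1+\frac{2q'}{(q-2)^2}\Big),\qquad\frac{d\tau}{dr}=-\frac uW.$$
By (i), $q'/(q-2)^2\to0$, and the first claim follows by integration from $+\infty$. Next, $f\tau/W=q\tau W/(2u)\sim q/(q-2)$. Finally, $d\ln U/d\ln\rho=-\tau W/u$ is bounded, and it tends to $0$ in Case II.

(iii) In Case I, $\beta=(q_\infty-2)/(q(\ln A)-2)$ and $J=\gamma\ell$. Moreover $\tau(A)\asymp A/W(A)\asymp e^{-\gamma s}\asymp\sqrt{XY}$. In Case II, $\beta=1$ and $J(y)=Ke^y/W(e^y)$, so that $-J'/J=\frac q2-1\ge\frac{q_0}2-1$. Moreover $A=\sqrt{U(X/K)U(Y/K)}$. In both cases, (ii) gives $A\asymp\UU$.
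\end{proof}

\begin{proof}[Proof of Lemma \ref{lemV}]
We may assume $w\ne0$. Let $r=\ln|Aw|$. Then $wV_w=q(r)V$, which gives the first part of \eqref{V1}.

\medskip\noindent\textbf{Case I.} Here
\begin{equation}\label{VI}
V=4\gamma^2K^2\frac{F(Aw)}{F(A)},\qquad 2V_y=2V_z=V_s=\beta V\big(q(r)-q(\ln A)\big).
\end{equation}
Since $q_0\le q\le C$, we get \eqref{V1} and \eqref{V2}. It is then enough to prove \eqref{V3} for large $s$.

If $|w|\le A^{-1/2}$, then $|V_s|\le CA^{-(q_0-2)/2}w^2$. If $|w|\ge A^{-1/2}$, then $r\ge\frac12\ln A$. So $|q(r)-q(\ln A)|$ tends to $0$ uniformly as $s\to\infty$, and it is also at most $C\omega(\frac12\ln A)\,|\ln|w||$. Since $V|\ln|w||\le Cw^2$ for $|w|\le1$, we obtain \eqref{V3} with $\epsilon=C\omega(\frac12\ln A)+CA^{-(q_0-2)/2}$. Finally, $|\beta'|\le C\omega(\ln A)$.

\medskip\noindent\textbf{Case II.} Now $\beta'=0$, and $\Theta$ is convex. Define $m$ by $2\Theta(m)=\Theta(y)+\Theta(z)$, so that $m\ge s$. Let $\bar q=\frac12(q(y)+q(z))$. Then
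\begin{equation}\label{VII}
V=\frac{2K^2F(e^sw)}{\sqrt{F(e^y)F(e^z)}}=2K^2e^{\Theta(r)-\Theta(m)},\qquad V_y=\tfrac12V\big(q(r)-q(y)\big),\qquad V_s=V\big(q(r)-\bar q\big).
\end{equation}
Since $m\ge s$, \eqref{V1} follows. We will prove that
\begin{equation}\label{two}
\bar q\le(1+\epsilon_1(s))\,q(m),\qquad V\big(q(m)-q(r)\big)\le\epsilon_2(s)\,N,
\end{equation}
with $\epsilon_1$ and $\epsilon_2$ bounded, nonincreasing and integrable. As $q(r)V\le N$, these bounds give $V(\bar q-q(r))\le C(\epsilon_1+\epsilon_2)N$. This is \eqref{V3}. It also gives $\bar qV\le CN$, hence \eqref{V2}.

\smallskip
\emph{First inequality in \eqref{two}.} Write $q=H(\Theta-\Theta(r_0))$ on $[r_0,\infty)$. If $H$ is concave, then $\bar q\le q(m)$. Assume that $H$ is convex. Being nondecreasing, positive and unbounded, it satisfies $H(\lambda)\ge c(1+\lambda)$. Set
$$k(\lambda)=\frac{\lambda H'(\lambda)-H(\lambda)+H(0)}{H(\lambda)}\ge0,\qquad\lambda=\Theta(m)-\Theta(r_0).$$
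We have $dm=d\lambda/H$ and $k/H=-(\lambda/H)'+H(0)/H^2$. Hence $k$ is integrable with respect to $m$, and it is therefore bounded and eventually nonincreasing. In particular $\lambda H'/H\le1+k$ is bounded, so that $H(2\lambda)\le CH(\lambda)$.

By convexity, $\bar q\le\frac12(H(0)+H(2\lambda))$ and $H(\lambda)\ge H(2\lambda)-\lambda H'(2\lambda)$. Thus
$$\bar q-q(m)\le\tfrac12k(2\lambda)H(2\lambda)\le Ck(2\lambda)\,q(m).$$
Since $m\ge s$, we may take $\epsilon_1(s)=C\sup\{k(\lambda'):\lambda'\ge\Theta(s)-\Theta(r_0)\}$.

\smallskip
\emph{Second inequality in \eqref{two}.} We may assume $r<m$. Let $j=\Theta(m)-\Theta(r)$, so that $j\ge q(r)(m-r)$. With $c_2=1-2/q_0$, we have
$$V=2K^2e^{-j+2(s-r)}w^2\le Ce^{-c_2j}w^2.$$
Moreover $d\sqrt q/d\Theta=\frac12q'q^{-3/2}$, so $\sqrt{q(m)}\le\sqrt{q(r)}+\omega(r)j$. Therefore
$$V\big(q(m)-q(r)\big)\le C\omega(r)\big(q(r)+j^2\big)V.$$
If $r\ge s/2$, the right-hand side is at most $C\omega(s/2)N$. If $r<s/2$, then $j\ge q(r)s/2$, so that $j\ge s$ and $q(r)\le2j$. The right-hand side is then at most $C(j+j^2)e^{-c_2j}w^2\le Ce^{-c_2s/2}N$. We may take $\epsilon_2(s)=C\omega(s/2)+Ce^{-c_2s/2}$.
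\end{proof}

\end{document}
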